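\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\oB}{\mathring B}
\newcommand{\oE}{\mathring E}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\it #2}\ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
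\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Symplectic embeddings of ellipsoids in dimensions six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McDuff showed that the $4$-dimensional ellipsoid $E(1,k)$ embeds in a ball
exactly when $k$ disjoint unit balls do. We prove this for $E(1,\dots,1,k)$
in every dimension. In dimensions $2n\ge6$ we determine which disjoint unions
of ellipsoids $E(r,\dots,r,a)$, $r\le a$, embed in a ball or a polydisc. We
also show that volume is the only obstruction to embedding arbitrary
ellipsoids in an arbitrary ellipsoid, once the shortest axis of the target
exceeds those of the sources by a factor $6(n-2)^{1.27}$. No factor less than
$n$ has this property. These results come from one embedding theorem for
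concave toric domains in convex toric domains and projective manifolds.
\end{abstract}
\maketitle

\section{Introduction.}

On $\C^n$ put $p_j=\pi|z_j|^2$ and $\theta_j=\arg z_j/2\pi$, so that the
standard symplectic form is $\om_0=\sum dp_j\wedge d\theta_j$. For
$P\subset\R^n_{\ge0}$ let $X_P=\{z:p(z)\in P\}$; its volume is the Lebesgue
measure of $P$. The ellipsoid with axes $a_1,\dots,a_n$ is
$$
E(a_1,\dots,a_n)=\Bigl\{\frac{p_1}{a_1}+\dots+\frac{p_n}{a_n}\le1\Bigr\}
\subset\C^n .
$$
We write $B(\mu)=E(\mu,\dots,\mu)$ and $\la E(a)=E(\la a)$, and use
$\oE,\oB$ for interiors. Embeddings are symplectic unless we say otherwise,
and an embedding of a compact set is defined on a neighborhood of it. An
ellipsoid $E$ {\it fully fills} $M$ if $\la E$ embeds in $M$ whenever
$\vol\la E<\vol M$.

Apart from volume, we shall meet the following classical obstructions.
\smallskip

\noindent(i) (Gromov \cite{G}) If $B(r)$ embeds in $\{p_1<b\}$ then $r<b$.
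If $B(r)\sqcup B(r')$ embeds in $\oB(\mu)$ then $r+r'<\mu$.
\smallskip

\noindent(ii) (Ekeland--Hofer \cite{EH}) List the positive integer multiples
of $a_1,\dots,a_n$ in nondecreasing order, with repetitions. If $E(a)$ embeds
in $\oB(\mu)$, the $n$th term of the list is less than $\mu$.
\smallskip

When $n=2$, McDuff \cite{M} proved that $E(1,k)$ embeds in $\oB(\mu)$ exactly
when $k$ disjoint unit balls do, and reduced every embedding problem between
rational ellipsoids to a ball packing problem. Complete answers in that
dimension followed \cite{MS,M2,CG}. When $n\ge3$ the packing problem for
balls in a ball was recently solved by OpenAI \cite{O}, confirming a
conjecture of Siegel and Yao \cite{SY}. This does not by itself produce
ellipsoids, since McDuff's passage from balls to ellipsoids rests on
$4$-dimensional inflation. Our first result is that her theorem nevertheless
holds in all dimensions.

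\begin{thm}\label{thm:1}
For all $n\ge2$ and $k\ge1$, the ellipsoid $E(1,\dots,1,k)\subset\C^n$ embeds
in $\oB(\mu)$ if and only if $k$ disjoint copies of $B(1)$ do. If $n\ge3$ and
$a\ge1$ is real, then $E(1,\dots,1,a)$ embeds in $\oB(\mu)$ if and only if
$$
\mu>\max\bigl\{a^{1/n},\ \min(a,2)\bigr\}.
$$
\end{thm}

\begin{cor}
For $n\ge3$ and $a\ge1$, $E(1,\dots,1,a)$ fully fills the ball if and only if
$a=1$ or $a\ge2^n$.
\end{cor}

Buse and Hind obtained these full fillings when $a^{1/n}$ is an integer
\cite{BH1}, which settles the range $a\le2^n$ of Theorem~\ref{thm:1}, and
when $a\ge(17/6)^n$ \cite{BH2}. Theorem~\ref{thm:1} is a special case of the
following criterion.

\begin{thm}\label{thm:union}
Let $n\ge3$, and let $E_i=E(r_i,\dots,r_i,a_i)$, $r_i\le a_i$, be finitely
many ellipsoids in $\C^n$. For each target $M$ below, $\bigsqcup E_i$ embeds
in $M$ if and only if $\sum\vol E_i<\vol M$ and the stated inequalities hold.
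\smallskip

\noindent{\rm(i)} $M=\oB(\mu)$: \ $\min(a_i,2r_i)<\mu$ for all $i$, and
$r_i+r_j<\mu$ for all $i\ne j$.
\smallskip

\noindent{\rm(ii)} $M$ is a product of open discs of areas
$b_1\le\dots\le b_n$: \ $r_i<b_1$ for all $i$.
\smallskip

\noindent{\rm(iii)} $M=\oE(b)$, where $b_1\le\dots\le b_n$,
$b_{n-1}\ge2b_1$ and $b_n\ge3b_1$: \ $r_i<b_1$ for all $i$.
\end{thm}

The case $a_i=r_i$ of (i) is the main theorem of \cite{O}. In all three
cases, $E(1,\dots,1,k)$ embeds in $M$ exactly when $k$ unit balls do.

We turn next to ellipsoids of arbitrary shape. Define $\ka=1.269\ldots$ by
$2^{-1/\ka}+3^{-1/\ka}=1$, and set
$$
C_2=3,\qquad C_n=6(n-2)^\ka\quad(n\ge3).
$$

\begin{thm}\label{thm:thin}
Let $b_1\le\dots\le b_n$. A finite disjoint union of ellipsoids, each having
an axis less than $b_1/C_n$, embeds in $\oE(b)$ if and only if its volume is
less than that of $E(b)$. This is false if $C_n$ is replaced by any number
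less than $n$.
\end{thm}

Guth's theorem on polydiscs \cite{Gu} gives an embedding of $E(a)$ in $E(b)$
when both the shortest axis and the volume of the target exceed those of the
source by a dimensional constant. Theorem~\ref{thm:thin} removes the constant
from the volume inequality. Buse and Hind \cite{BH2} proved that sufficiently
eccentric ellipsoids fully fill a given ellipsoid, but their thresholds are
very large. For instance, in \cite{BH1} the $6$-ball is fully filled by
$E(1,a,b)$, $a,b\ge1$, when $a^2+b^2\ge1.41\times10^{101}$, while
Theorem~\ref{thm:thin} needs only $ab\ge216$. For some ellipsoids with
several long axes we get the exact answer.

\begin{prop}\label{prop:r}
Let $1\le r\le n/3$ and $a\ge1$. The ellipsoid with $n-r$ axes equal to $1$
and $r$ axes equal to $a$ embeds in $\oB(\mu)$ if and only if
$\mu>\max\{a^{r/n},\min(a,2)\}$.
\end{prop}

\head{The source of the embeddings.}
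Put $m=n-1\ge1$. We allow two kinds of target $M$ of real dimension $2n$.
Each comes with an affine variety $Y$ and a notion of {\it size} for regular
functions on $Y$.
\smallskip

\noindent{\bf(T)} $M=X_P$, where $P\subset\R^n_{>0}$ is bounded, open and
convex, and $Y=(\C^*)^n$. For a Laurent polynomial $F$, let $Q(F)$ be the
convex hull of $0$ and the exponents of $F$. Then $F$ has size at least $c$
if $\overline P$ contains a translate of $c\,Q(F)$.
\smallskip

\noindent{\bf(P)} $M\subset\C P^N$ is a closed connected complex submanifold,
with the Fubini--Study form giving lines area $1$, and
$Y=M\cap\C^N\ne\emptyset$. The restriction of a polynomial of degree $d$ has
size at least $c$ if $c\le1/d$.

\begin{defn}
A vector $(c_1,\dots,c_m)$ of positive numbers is {\bf admissible} for $M$ if
there is a dominant map $F=(F_1,\dots,F_m):Y\to\C^m$ such that $F_j$ has size
at least $c_j$ and every component of a general fiber is a curve of positive
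geometric genus.
\end{defn}

A {\it profile} is a continuous convex function $H:\R^m_{\ge0}\to[0,\infty)$
with compact support. It defines the concave toric domain
$$
X(H)=\bigl\{(z,\zeta)\in\C^m\times\C:\ p(z)\in\supp H,\
\pi|\zeta|^2\le H(p(z))\bigr\}.
$$
Thus $E(a)=X(H)$ for $H=a_n\max(0,1-\sum_{j\le m}p_j/a_j)$.

\begin{thm}\label{thm:main}
Let $c$ be admissible for $M$, and let $H_1,\dots,H_l$ be profiles supported
in $\{\sum p_j/c_j<1\}$. If $\sum\vol X(H_i)<\vol M$, then
$\bigsqcup X(H_i)$ embeds in $M$.
\end{thm}

\begin{cor}
Let $M\subset\C P^N$ be as in {\rm(P)}, of degree $d$, and suppose that its
general linear curve section has positive genus. Then $E(1,\dots,1,a)$ fully
fills $M$ for every $a\ge d$.
\end{cor}

\begin{proof}
Choose the hyperplane at infinity and linear functions $F_j$ in general
position. This shows that $(1,\dots,1)$ is admissible. If
$\la E(1,\dots,1,a)$ has less volume than $M$ then $\la^na<d$, so $\la<1$ and
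Theorem~\ref{thm:main} applies.
\end{proof}

For a hypersurface of degree $d\ge3$, the corresponding threshold in
\cite{BH2} is greater than $(25d/16)^{n/2}$.

\begin{rmk}
The proof of Theorem~\ref{thm:main} has two halves. The first fills a bundle
with toric fibers over a surface that has a handle. This half is the method
of \cite[\S\S2--3]{O}, where it is applied to balls; the rearrangement
operator, the fixed point argument and the deformation over the handle are
all due to that paper. We give a full proof of the version that we need. The
use of a handle to gain flexibility goes back to Polterovich and Guth; see
\cite{Gu}.

The second half finds such a bundle of nearly full volume in the target, in
the spirit of Biran \cite{B} and Opshtein \cite{Op}. In \cite{O} this is done
by three special degenerations, for a ball and for the complement of one ball
in another; the first of these would suffice for Theorem~\ref{thm:1}. The new
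ingredients here are Proposition~\ref{prop:model}, which supplies a bundle
for every target and every admissible vector, and the splitting argument of
\S\ref{ss:several}. The former adapts the use of Okounkov bodies by Kaveh
\cite{K} and Witt Nystr\"om \cite{WN}, together with differentiation at a
very general point as in \cite{EKL}. For recent algebraic work on the related
problem of maximal multipoint and weighted Seshadri constants see
\cite{O2,N,Ev}; none of it is used below.
\end{rmk}

\begin{rmk}
We do not find the best constant in Theorem~\ref{thm:thin}, nor show that it
grows linearly in $n$. The embedding problem for an arbitrary ellipsoid into
a ball also remains open for $n\ge3$; see \cite{Si}.
\end{rmk}

\head{Organization of the paper.}
Theorem~\ref{thm:main} is proved in \S2. In \S\ref{ss:one} we exhibit
admissible vectors and deduce Theorems~\ref{thm:union} and~\ref{thm:1}.
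Theorem~\ref{thm:thin} and Proposition~\ref{prop:r} are proved in
\S\ref{ss:several}.

\section{Embedding concave domains of small cross section.}

\subsection{Rearranging convex functions.}

A {\it rounded base} is a compact set
$\De=\{p\in\R^m_{\ge0}:\nu(p)\le1\}$, where $\nu:\R^m\to\R$ is smooth and
convex, $\nu(0)<1$, and all $\p\nu/\p p_j$ are positive. We put
$U=\{z\in\C^m:\nu(p(z))<1\}$, and regard functions on $\De$ as
$T^m$-invariant functions on $X_\De=\overline U$.

Fix $j$, and write points of $\De$ as $(q,t)$, where $t=p_j$ and $q$ collects
the other coordinates. For given $q$, the variable $t$ ranges over a chord
$[0,\ell(q)]$, where $\ell$ is smooth and concave. For a continuous convex
function $K$ on $\De$ define
$$
R_jK(q,t)=\min_{0\le x\le\ell(q)-t}\ \max\{K(q,x),K(q,x+t)\}.
$$
This is continuous. It is convex, being a partial minimum of a convex
function on a convex set. Clearly $\|R_jK-R_jK'\|\le\|K-K'\|$ in the uniform
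norm. Moreover $R_jK(q,t)\le c$ exactly when $\{K(q,\cdot)\le c\}$ contains
an interval of length $t$. Hence on each chord $R_jK$ is the nondecreasing
rearrangement of $K$. It follows that $R=R_m\cdots R_1$ preserves the mean,
the maximum and the minimum, and that $RK(0)=\min K$.

\begin{lemma}\label{le:real}
For every continuous convex $K$ and every $\eps>0$ there is a compactly
supported Hamiltonian diffeomorphism $\psi$ of $U$ with
$K\circ\psi\le RK+\eps$.
\end{lemma}

\begin{proof}
It is enough to find, for all $K,j,\eps$, a map $\psi_j$ with
$K\circ\psi_j\le R_jK+2\eps$. Indeed, we then apply this to
$R_{j-1}\cdots R_1K$ for each $j$ and take $\psi=\psi_1\circ\dots\circ\psi_m$.

Choose $0<\de_0<\ell(0)$ so that $K$ varies by less than $\eps$ on chords of
length at most $2\de_0$. For $q$ in the compact convex set $\{\ell\ge\de_0\}$
and $x\in[0,1]$ put
$$
K_q(x)=K(q,\ell(q)x),\qquad K_q^*(x)=R_jK(q,\ell(q)x).
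$$
Choose $0<\de<1/4$ so that each $K_q^*$ varies by less than $\eps$ on
intervals of length $2\de$.

There is a smooth family of proper functions $L_q(x,\theta)$ with positive
definite Hessian on the square $(0,1)^2$, such that $L_q>K_q(x)$ everywhere
and $L_q<K_q(x)+\eps$ off a set of area $\de$. To get it, approximate
$K_q+\eps/2$ by a smooth family of convex functions, using Bernstein
polynomials in $x$ and a partition of unity in $q$, and add a small multiple
of $\frac1{x(1-x)}+\frac1{\theta(1-\theta)}$.

The level curves of $L_q$ are starshaped about its minimum point, which
depends smoothly on $q$. By interpolating radial functions, modify the curves
that enclose area less than $\de$ so that the innermost ones are round
circles. Action--angle coordinates for these curves, with the angle measured
from a fixed ray, are polar coordinates near the center. They give a smooth
family of area preserving diffeomorphisms $\iota_q$ from the open disc $D$ of
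area $1$ to the square, taking the centered disc $D(t)$ of area $t\ge\de$
onto a sublevel set of $L_q$. For $t\le1-2\de$ the set
$\{L_q\le K_q^*(t+2\de)+\eps\}$ has area at least $t+\de$, and so contains
$\iota_q(D(t))$. Now regard $(x,\theta)$ as the standard action--angle
coordinates on $D$ slit along a radius. Then
\begin{equation}\label{eq:disc}
K_q\bigl(\pi|\iota_q(\zeta)|^2\bigr)\le K_q^*(\pi|\zeta|^2)+2\eps
\qquad\text{for }\zeta\in D(1-2\de).
\end{equation}

Area preserving embeddings of a closed disc into $D$ form a connected space.
Join the inclusion of $D(1-\de)$ to $\iota_0$, and continue along
$s\mapsto\iota_{sq}$. Cutting off the Hamiltonians that generate this path,
we obtain a smooth family $h_s(q,\zeta)$, supported in a fixed compact subset
of $D$, whose time one map equals $\iota_q$ on $D(1-2\de)$. This map
satisfies \eqref{eq:disc} on all of $D$, because
$\max K_q=K_q^*(1)\le K_q^*(t)+\eps$ for $t\ge1-2\de$.

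Finally, let $\chi(q)$ be a cutoff function supported in $\{\ell>\de_0\}$ and
equal to $1$ on $\{\ell\ge2\de_0\}$. The Hamiltonian
$\chi(q)\ell(q)\,h_s(q,z_j/\sqrt{\ell(q)})$ has compact support in $U$, and
its flow preserves $q$. Its time one map $\psi_j$ satisfies the required
inequality by \eqref{eq:disc} where $\ell\ge2\de_0$, and by the choice of
$\de_0$ elsewhere.
\end{proof}

The next statement is a variant of the Hamiltonian comparison lemma of
\cite{O}.

\begin{lemma}\label{le:comp}
Let $f$ be a continuous concave function on $\De$ that has positive mean
$\bar f$ and is positive where $\nu=1$. Then there are a smooth function
$K(p)$ and a compactly supported Hamiltonian diffeomorphism $\psi$ of $U$
such that $K\circ\psi<K+f$ on $X_\De$.
\end{lemma}

\begin{proof}
For $0<\la<1$ the map $u\mapsto R(\la u-f)$ is a contraction of the complete
space of continuous convex functions on $\De$. Its fixed point $u$ satisfies
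$$
(1-\la)\bar u=-\bar f,\qquad (1-\la)\|u\|\le\|f\|,\qquad u(0)=\min u .
$$
We claim that $u<0$ if $\la$ is near $1$. Since $\la u-f$ is convex and has
the same maximum as $u$, we have $\max u=\la u(e)-f(e)$ at some extreme point
$e$ of $\De$. Either $\nu(e)=1$ or $e=0$. In the first case
$(1-\la)\max u\le-f(e)<0$. In the second,
$$
\max u-\min u=(\la-1)u(0)-f(0)\le2\|f\|,
$$
so that $\max u\le2\|f\|-\bar f/(1-\la)$. This proves the claim.

For such $\la$ the function $K=\la u-f$ satisfies $RK=u<\la u=K+f$.
Lemma~\ref{le:real} now gives $\psi$. The inequality is strict on a compact
set, so it survives a uniform approximation of $K$ by a polynomial.
\end{proof}

\subsection{Filling a bundle over a surface with a handle.}

Let $S$ be a compact connected oriented surface with boundary. A $1$-form
$\La$ on $S\times X_\De$ is {\it horizontal} if it vanishes on vectors
tangent to the second factor. It is thus a family of $1$-forms on $S$
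parametrized by $z$, and we write $d_S\La$ for the family of their
differentials. If $\La$ is also $T^m$-invariant, its coefficients Poisson
commute, and therefore
\begin{equation}\label{eq:top}
(\om_0+d\La)^n=n\,\om_0^m\wedge d_S\La .
\end{equation}

\begin{defn}
A {\bf model} for the profiles $H_1,\dots,H_l$ consists of a rounded base
$\De$ with all $\supp H_i\subset\{\nu<1\}$, a surface $S$ as above of
positive genus, a smooth invariant horizontal form $\La$ with $d_S\La>0$, and
a continuous concave function $G$ on $\De$, such that
$$
0<G<\int_Sd_S\La\ \text{ on }\De,\qquad \int_\De G>\sum_i\int H_i .
$$
\end{defn}

\begin{prop}\label{prop:handle}
For any model, $\bigsqcup X(H_i)$ embeds in $(S\times U,\om_0+d\La)$.
\end{prop}

\begin{proof}
Put $H=\sum H_i$. Lemma~\ref{le:comp} applies to $f=G-H$ and gives $K,\psi$
with
\begin{equation}\label{eq:comp}
K\circ\psi<K+G-H .
\end{equation}
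Concavity is not needed again, so we may perturb $G$ to be smooth. Choose
$\eps>0$ with $G+2\eps<\int_Sd_S\La$.

We shall deform $\La$ through horizontal forms $\La_\tau$ that are unchanged
near $\p S\times U$, are invariant for $z$ outside a compact invariant subset
of $U$, and have $\om_0+d\La_\tau$ symplectic. Such a deformation preserves
the symplectomorphism type of $S\times U$. Indeed, the Moser vector field
vanishes near $\p S\times U$. Where the forms are invariant, $p$ is a moment
map and $\p_\tau\La_\tau$ vanishes on the torus orbits, so the field
preserves $p$. Its flow is therefore complete.

\step{1}{Collecting the area in an annulus.}
Let $\Nn=[-1,1]\times\R/\Z$ be a nonseparating annulus in the interior of
$S$, with positively oriented coordinates $(s,t)$ that extend a little beyond
$\Nn$. Some closed curve crosses $\Nn$ exactly once. Hence there is a closed
$1$-form $\eta$ on $S$ that vanishes near $\p S$ and equals $dt$ near $\Nn$.
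Let $\chi(s)$ be smooth and nondecreasing, equal to $0$ for $s\le0$ and to
$1$ for $s\ge\frac12$, and put $y_0=\eps s+\chi(s)G(p)$.

The area form $d_S(y_0\,dt)$ gives $\Nn$ area $G+2\eps$. It therefore extends
to a smooth invariant family of area forms on $S$ that equal $d_S\La$ near
$\p S$ and have the same integrals as $d_S\La$. Write this family as
$d_S(\La+\La')$, with $\La'$ invariant, horizontal, and zero near $\p S$.
Near $\Nn$ the form $\La+\La'-y_0\,dt$ is $d_S$-closed, and so equals
$c\,\eta+d_Sh$, with $c=c(z)$ and $h$ invariant. Cut off $h$ away from $\Nn$
and subtract $c\,\eta+d_Sh$ from $\La'$. By \eqref{eq:top}, the linear path
from $\La$ to $\La+\La'$ is a deformation of the kind allowed. So we may
assume that $\La=y_0\,dt$ near $\Nn$.

\step{2}{Inserting $\psi$.}
Take a compactly supported Hamiltonian isotopy $\psi_s$ of $U$ with
$\psi_s=\psi$ for $s\le-\frac12$ and $\psi_s={\rm id}$ for $s\ge0$. Define
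$\Xi(s,t,z)=(s,t,\psi_s(z))$ on $\Nn\times U$. The generating Hamiltonian
$J(s,z)$, taken with the appropriate sign, is supported in
$[-\frac12,0]\times U$ and satisfies
$$
\Xi^*\bigl(\om_0+d(J\,ds)\bigr)=\om_0 .
$$
Add $\tau J\,ds$ to $\La$, for $0\le\tau\le1$. On the support of $J$ the
resulting $2$-form is $\om_0+\tau\,dJ\wedge ds+\eps\,ds\wedge dt$, which is
nondegenerate for every $\tau$.

\step{3}{Inserting $K$.}
For $0\le\tau\le1$ define
$$
y_\tau=\eps s+\tau K\circ\psi+\chi(s)\bigl(G+\tau K-\tau K\circ\psi\bigr),
$$
and put
$$
\La_\tau=J\,ds+(y_\tau\circ\Xi^{-1})\,dt\ \text{ over }\Nn,\qquad
\La_\tau=\La+\tau K\eta\ \text{ over }S\smallsetminus\Nn .
$$
Near $s=\pm1$ we have $y_\tau\circ\Xi^{-1}=y_0+\tau K$, so the two formulas
fit together. Also $\La_0$ is the form reached in Step 2. The form
$\om_0+d\La_\tau$ is symplectic off $\Nn$ by \eqref{eq:top}. Over $\Nn$ its
pullback by $\Xi$ is $\om_0+dy_\tau\wedge dt$. This is symplectic because
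$G>0$ and \eqref{eq:comp} imply that $\p_sy_\tau\ge\eps$.

At $\tau=1$ we use $y=y_1$ as a coordinate in place of $s$. This identifies
$\Nn\times U$ with the region
$$
\{K\circ\psi-\eps\le y\le K+G+\eps\}\ \subset\
\bigl(U\times\R\times\R/\Z,\ \om_0+dy\wedge dt\bigr).
$$

\step{4}{Stacking the domains.}
Put $\de=\eps/l$. Choose smooth functions $h_0(p),\dots,h_l(p)$ on $\De$ with
$$
K+G-H-\eps<h_0,\qquad h_{i-1}+H_i+\de<h_i,\qquad h_l<K+G+\eps .
$$
By \eqref{eq:comp}, the disjoint layers $\{h_{i-1}<y<h_i\}$ lie in the region
just found. Any closed centered disc has an area preserving embedding
$\zeta\mapsto(x(\zeta),t(\zeta))$ into $\R\times(0,1)$ with
$0<x(\zeta)<\pi|\zeta|^2+\de$. (See \cite[Ch.~3]{Sch}, or rescale the map
$\iota_q$ constructed above for $K_q(x)=x$.) Consider
$$
(z,\zeta)\mapsto\bigl(z',\ x(\zeta)+h_{i-1}(p),\ t(\zeta)\bigr),\qquad
z'_j=\exp\Bigl(-2\pi\sqrt{-1}\;t(\zeta)\frac{\p h_{i-1}}{\p p_j}\Bigr)z_j .
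$$
This map is injective. It is symplectic, since the rotation of $z$
contributes $-dh_{i-1}\wedge dt$ and the shift of $y$ contributes
$dh_{i-1}\wedge dt$. It takes $X(H_i)$ into the $i$th layer.
\end{proof}

\subsection{Approximating the target by models.}

Theorem~\ref{thm:main} is an immediate consequence of
Proposition~\ref{prop:handle} and the following result.

\begin{prop}\label{prop:model}
Under the hypotheses of Theorem~\ref{thm:main} there is a model for
$H_1,\dots,H_l$ such that $(S\times X_\De,\om_0+d\La)$ embeds in $M$.
\end{prop}

We normalize $d^c$ by $d^c\log|z_j|^2=d\theta_j$. We shall use the following
standard fact \cite[\S4.2]{F}.
\smallskip

\noindent$(*)$ {\it If finitely many vectors $\al$ affinely span $\R^d$ and
$\rho_\al>0$, then the gradient of $\xi\mapsto\log\sum\rho_\al e^{\al\cdot\xi}$
is a diffeomorphism from $\R^d$ onto the interior of their convex hull.}
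\smallskip

Let $V_k$ be the following space of functions on $Y$: in case (T), the
Laurent polynomials with exponents in $kP$; in case (P), the restrictions of
polynomials of degree at most $k$. By a {\it unit} we mean a Laurent monomial
in case (T) and the constant $1$ in case (P). Then:
\smallskip

\noindent(a) $V_kV_{k'}\subset V_{k+k'}$ and $\dim V_k=k^n\vol M+o(k^n)$.
\smallskip

\noindent(b) Every regular function on $Y$, multiplied by a suitable unit,
lies in some $V_k$.
\smallskip

\noindent(c) If $F$ has size at least $c$ and $0<c'<c$, then for all large
$k$ the product of $F^{\lceil c'k\rceil}$ with a suitable unit lies in $V_k$.
\smallskip

\noindent To check (c) in case (T), take $c'<c''<c$. The open set $P$
contains a translate of $c''Q(F)$, so for large $k$ the set $kP$ contains an
integral translate of $kc''Q(F)\supset\lceil c'k\rceil Q(F)$.

\begin{lemma}\label{le:pot}
Let $k$ be large, let $(s_v)$ be any basis of $V_k$, and put
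$\Phi=\frac1k\log\sum|s_v|^2$. Then $dd^c\Phi$ is a K\"ahler form on $Y$, and
every compact subset of $(Y,dd^c\Phi)$ embeds in $M$.
\end{lemma}

\begin{proof}
In case (P) the basis defines a projective embedding of $M$ by sections of
$\mathcal O(k)$. Thus $dd^c\Phi$ extends to a K\"ahler form on $M$
cohomologous to the given one, and Moser's theorem applies.

In case (T), for large $k$ the space $V_k$ contains a monomial together with
its products with $z_1,\dots,z_n$, so $dd^c\Phi$ is K\"ahler. Put
$P_k=\conv(P\cap\frac1k\Z^n)$, and choose $k'$ so that $P_k$ lies in the
interior of $P_{k'}$. Let
$\Psi=\frac1{k'}\log\sum_{\al\in k'P\cap\Z^n}|z^\al|^2$. By $(*)$, applied
with $\xi_j=\log|z_j|^2$, the manifold $(Y,dd^c\Psi)$ is symplectomorphic to
$X_{{\rm int}P_{k'}}\subset M$. Moreover $\Psi-\Phi\to+\infty$ as
$|\xi|\to\infty$. Given a compact set, choose a constant $C_0$ with
$\Phi+C_0>\Psi+1$ on it. A regularized maximum $\Psi'$ of $\Phi+C_0$ and
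$\Psi$ is smooth and strictly plurisubharmonic, equals $\Phi+C_0$ near the
given set, and equals $\Psi$ outside a larger compact set. Moser's argument
identifies $(Y,dd^c\Psi')$ with $(Y,dd^c\Psi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $F=(F_1,\dots,F_m)$ be a map showing that $c$ is admissible.

\step{1}{Leading exponents.}
Choose a regular function $F_n$ such that $F_1,\dots,F_n$ are local
coordinates at every point of a nonempty Zariski open set $Y^0\subset Y$. Let
$\p_1,\dots,\p_n$ be the corresponding commuting vector fields. For each $k$,
list a basis of $V_k$ as a row vector $\mathbf s$, and form the matrix with
rows $\p^v\mathbf s$, $v\in\N^n$, where $\N=\{0,1,\dots\}$. These matrices
have countably many minors in all. Choose $x_0\in Y^0$ at which no minor
vanishes unless it vanishes identically, and such that the component $C$
through $x_0$ of the fiber of $F|_{Y^0}$ has positive genus. Subtracting
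constants does not affect sizes, so we may assume that $F_j(x_0)=0$ for
$1\le j\le n$.

Order $\N^n$ lexicographically. The {\it leading exponent} of a nonzero
function $s$ is the least $v$ with $\p^vs(x_0)\ne0$. Let $A_k$ be the set of
leading exponents of elements of $V_k$. Gaussian elimination gives
$|A_k|=\dim V_k$, and (a) gives $A_k+A_{k'}\subset A_{k+k'}$.

We claim that $A_k$ is {\it down-closed}: if $v\notin A_k$ then
$v+e_j\notin A_k$. Indeed, $v\notin A_k$ means that $\p^v\mathbf s(x_0)$ is a
linear combination of rows $\p^{v'}\mathbf s(x_0)$ with $v'<v$. By the choice
of $x_0$, this is equivalent to the existence of a finite relation
$\p^v\mathbf s=\sum_{v'<v}h_{v'}\p^{v'}\mathbf s$ with rational functions
$h_{v'}$. Applying $\p_j$ produces such a relation for $v+e_j$.

\step{2}{The base $\De$ and the function $G$.}
The polytope $\Om=\frac1k\conv A_k$ is down-closed in $\R^n_{\ge0}$. By (b),
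applied to $F_1\cdots F_n$, some $A_{k_0}$ contains $(1,\dots,1)$. For
$k>k_0$ it follows that $A_k$ contains $0,e_1,\dots,e_n$, and that
$\conv A_k$ contains the cube $v+[0,1]^n$ for each $v\in A_{k-k_0}$. So (a)
shows that $\Om$ has measure at least $\vol M-o(1)$. By (c), for any
$c_j'<c_j$ and large $k$ the polytope $\Om$ contains the points $c'_je_j$,
$j\le m$.

Write $\Om=\{(p,y):p\in\De_0,\ 0\le y\le G_0(p)\}$, where
$\De_0\subset\R^m_{\ge0}$ is a down-closed polytope and $G_0$ is continuous
and concave, with $G_0(0)>0$. By the above we may fix $k$ so large that
Lemma~\ref{le:pot} holds, that $\int G_0>\sum\int H_i$, and that all
$\supp H_i$ lie in $\la\De_0$ for some $\la<1$. After increasing $\la$ we
also have $\int_{\la\De_0}G_0>\sum\int H_i$.

We can write $\De_0=\{p\ge0:\ell_i(p)\le1\text{ for all }i\}$, with finitely
many linear functions $\ell_i$ having nonnegative coefficients. Put
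$$
\nu(p)=\sum_i\exp\Bigl(T\bigl(\ell_i(p)+\de\textstyle\sum_jp_j-1\bigr)\Bigr).
$$
For small $\de>0$ and large $T$ this defines a rounded base $\De$ with
$\la\De_0\subset\{\nu<1\}$ and $\De\subset\la'\De_0$ for some $\la'<1$. By
concavity $G_0>0$ on $\De$. Set $G=G_0-\eps$, with $\eps>0$ so small that
$G>0$ on $\De$ and $\int_\De G>\sum\int H_i$.

\step{3}{Degeneration to $C\times\C^m$.}
For $v=(\al,i)\in A_k\subset\N^m\times\N$, choose $s_v\in V_k$ with leading
exponent $v$. These functions form a basis. If $\al'<\al$, the restriction of
$\p^{(\al',0)}s_v$ to $C$ has zero Taylor series at $x_0$ and so vanishes.
The function $g_v=\frac1{\al!}\p^{(\al,0)}s_v|_C$ vanishes to order exactly
$i$ at $x_0$.

Let $\overline C$ be the smooth projective completion of $C$. Let
$Z\subset\overline C$ be a finite set containing
$\overline C\smallsetminus C$, the point $x_0$, the zeros of all $g_v$, and
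the critical points of the nonconstant function $g_{e_n}/g_0$. On
$(\overline C\smallsetminus Z)\times\C^m$ define
$$
\Phi_0(x,w)=\frac1k\log\sum_{v=(\al,i)\in A_k}|w^\al g_v(x)|^2 .
$$
The form $dd^c\Phi_0$ is K\"ahler, because $g_{e_n}/g_0$ and the
$w_jg_{e_j}/g_0$ are local coordinates.

We claim that every compact subset of this K\"ahler manifold embeds in $M$.
For $x$ in a relatively compact open subset of $\overline C\smallsetminus Z$
and small $u\in\C^m$, the holomorphic flows of $\p_1,\dots,\p_m$ define an
injective local biholomorphism $\Theta(x,u)\in Y$ with $\Theta(x,0)=x$. We
have
$$
s_v\circ\Theta=u^\al g_v(x)+(\text{terms in }u^{\al'},\ \al'>\al).
$$
Take an integer $b$ larger than every entry of every element of $A_k$, and
put $\ga_j=b^{m-j}$. Then $\al'>\al$ implies $\ga\cdot\al'>\ga\cdot\al$
whenever $(\al,i)\in A_k$. Substitute $u_j=\tau^{\ga_j}w_j$. As $\tau\to0$,
the functions $\tau^{-\ga\cdot\al}s_v\circ\Theta$ converge to $w^\al g_v$,
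with all derivatives, on compact sets. So the potentials $\Phi_\tau$ of the
bases $(\tau^{-\ga\cdot\al}s_v)$ converge in these coordinates to $\Phi_0$.
For small $\tau$ the Moser flow of the linear path from $dd^c\Phi_0$ to
$dd^c\Phi_\tau$ is therefore defined up to time one near the given compact
set. The claim now follows from Lemma~\ref{le:pot}.

\step{4}{The form $\La$.}
The potential $\Phi_0$ is a smooth function of $x$ and $r_j=|w_j|^2$, with
$\p\Phi_0/\p r_j>0$. Put
$$
z_j=w_j\Bigl(\frac1\pi\frac{\p\Phi_0}{\p r_j}\Bigr)^{1/2},
\quad\text{so that}\quad p_j=r_j\frac{\p\Phi_0}{\p r_j},\qquad
d^c\Phi_0=\sum_jp_j\,d\theta_j+\La,
$$
where $\La=d^c_x\Phi_0$ is computed with $w$ fixed. For each $x$ the map
$w\mapsto z$ pulls $\om_0$ back to a K\"ahler form, and so is a local
diffeomorphism. Apply $(*)$ on each stratum where $w_j\ne0$ exactly for
$j\in I$. There $r\mapsto p$ is a bijection onto the relative interior of
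$\De_0\cap\R^I$. Hence $w\mapsto z$ is injective, and its image contains a
neighborhood of $X_\De$ independent of $x$. In the coordinates $(x,z)$ the
form $\La$ is invariant and horizontal, and $dd^c\Phi_0=\om_0+d\La$. By
\eqref{eq:top}, $d_S\La>0$.

\step{5}{The area of the surface.}
Let $S_\rho$ be the complement in $\overline C$ of the coordinate discs
$|\zeta|<\rho$ about the points of $Z$. It remains to show that
$\int_{S_\rho}d_S\La>G$ on $\De$ for small $\rho$.

Fix $p\in\De$, let $I=\{j:p_j>0\}$, and put
$$
\phi(x)=\min_r\Bigl(\Phi_0(x,r)-\sum_{j\in I}p_j\log r_j\Bigr),
$$
the minimum being over the stratum belonging to $I$. It is attained at the
point with moment $p$, so the value of $\La$ at $p$ is $d^c\phi$. Write
$k\,(p,G_0(p))=\sum t_vv$ as a convex combination of points $v=(\al,i)$ of
$A_k$. If $t_v>0$ then $\al$ is supported in $I$. A sum of positive numbers
is at least any weighted geometric mean of them, and $(\al,0)\in A_k$
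whenever $(\al,i)\in A_k$. Hence
$$
\phi\ \ge\ h:=\frac1k\sum t_v\log|g_v|^2
\qquad\text{and}\qquad
\phi\ \ge\ \frac1k\sum t_v\log|g_{(\al,0)}|^2 .
$$
The function $h$ is harmonic off $Z$ and equals $G_0(p)\log|\zeta|^2+O(1)$
near $x_0$, while the second inequality bounds $\phi$ from below near $x_0$.
Thus $\phi-h$ is subharmonic and nonnegative on
$\overline C\smallsetminus Z$, and is at least $-G_0(p)\log|\zeta|^2-O(1)$
near $x_0$.

Near each point of $Z$, the mean of $\phi-h$ over the circle $|\zeta|=\rho$
is a convex function of $-\log\rho^2$. Its limiting slope as $\rho\to0$ is
nonnegative, and at $x_0$ is at least $G_0(p)$. By Stokes' theorem
$\int_{S_\rho}dd^c\phi$ is the sum of the slopes at radius $\rho$. Therefore
$$
\lim_{\rho\to0}\int_{S_\rho}d_S\La\ \ge\ G_0(p)\ >\ G(p).
$$
The integrals are continuous in $p$ and increase as $\rho$ decreases. Since
$\De$ is compact, a single $\rho$ works for all $p$. With $S=S_\rho$ we have
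a model, and it embeds in $M$ by Step 3.
\end{proof}

\section{Embedding ellipsoids into balls, polydiscs and ellipsoids.}

To apply Theorem~\ref{thm:main} to an open ellipsoid or polydisc we remove
its coordinate hyperplanes. This leaves a target of type (T) with the same
volume.

\subsection{The case of one long axis.}\label{ss:one}

\begin{lemma}\label{le:adm}
Let $M=X_P$ be of type {\rm(T)}. In {\rm(ii)} and {\rm(iii)} assume $n\ge3$.
\smallskip

\noindent{\rm(i)} If $\overline P$ contains a translate of
$\conv(0,b_1e_1,\dots,b_ne_n)$, with the $b_j$ in any order, then
$\bigl(\min(b_1/2,b_2/3),b_3,\dots,b_n\bigr)$ is admissible.
\smallskip

\noindent{\rm(ii)} If $\overline P$ contains a translate of $[0,s]^n$, then
$(s,\dots,s)$ is admissible.
\smallskip

\noindent{\rm(iii)} Suppose that $\overline P$ contains a translate of the
triangle $c_j\conv(e_j,2e_j,2e_n)$ for $j=1,2$, and a translate of the
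segment $[0,c_je_j]$ for $3\le j<n$. Then $c$ is admissible.
\end{lemma}

\begin{proof}
For (i) take $F=(z_1^2+z_2^3,z_3,\dots,z_n)$, and for (ii) take
$F=(z_1+z_2+z_3,\ z_1z_2z_3,\ z_4,\dots,z_n)$. The fiber over a general point
$t$ is a Zariski open subset of a smooth plane cubic, respectively
$z_1^2+z_2^3=t_1$ and $z_1z_2(t_1-z_1-z_2)=t_2$.

For (iii) take $F_j=z_j+z_n^2/z_j$ for $j=1,2$, and $F_j=z_j$ for $3\le j<n$.
For $j=1,2$ we have $e_j+Q(F_j)=\conv(e_j,2e_j,2e_n)$, and on the fiber over
$t$ we have $(2z_j-t_j)^2=t_j^2-4z_n^2$. So each component of a general fiber
maps nonconstantly to the genus one curve
$y^2=(t_1^2-4z_n^2)(t_2^2-4z_n^2)$, and hence has positive genus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:union}]
A compact subset of $M$ lies in a smaller rescaled copy of $M$, so the strict
volume inequality is necessary. The other conditions are necessary by the
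obstructions listed in \S1: note that $B(r_i)\subset E_i$, and that the $n$th
term of the Ekeland--Hofer list for $E_i$ is $\min(a_i,2r_i)$.

In cases (ii) and (iii) the vector $(b_1,\dots,b_1)$ is admissible. For the
polydisc this is Lemma~\ref{le:adm}(ii). For the ellipsoid it is
Lemma~\ref{le:adm}(i), with the axes in the order
$b_{n-1},b_n,b_1,\dots,b_{n-2}$. Theorem~\ref{thm:main} then gives the
embedding.

In case (i) rescale so that $\mu=1$. By Lemma~\ref{le:adm}(iii) the vector
$(\frac12,\dots,\frac12)$ is admissible for the ball, which settles the case
when all $r_i<\frac12$. Otherwise we may suppose that $r_1\ge\frac12$. Then
$r_1\le a_1<1$, and $r_i<s:=1-r_1\le\frac12$ for $i>1$. Embed $E_1$ by the
inclusion. Up to coordinate hyperplanes its complement is $X_P$, where
$$
P=\Bigl\{p\in\R^n_{>0}:\ \sum_{j\le n}p_j<1,\quad
\frac{p_1+\dots+p_{n-1}}{r_1}+\frac{p_n}{a_1}>1\Bigr\}.
$$
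This set is convex. For each $j<n$ its closure contains the triangle
$$
(1-2s)e_1+s\,\conv(e_j,2e_j,2e_n).
$$
Indeed, the vertices have nonnegative coordinates with sum at most $1$, and
the second linear function takes at them the values
$$
\frac{1-s}{r_1}=1,\qquad\frac1{r_1}\ge1,\qquad
\frac{1-2s}{r_1}+\frac{2s}{a_1}\ge1 .
$$
So $(s,\dots,s)$ is admissible for $X_P$, and Theorem~\ref{thm:main} embeds
the remaining ellipsoids there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The case $n=2$ is \cite[Theorem~1.1]{M}, and the case $k=1$ is trivial. For
$n\ge3$ the second statement is Theorem~\ref{thm:union}(i) for a single
ellipsoid. By the same theorem, when $k\ge2$ both $E(1,\dots,1,k)$ and the
union of $k$ unit balls embed in $\oB(\mu)$ exactly when
$\mu>\max(k^{1/n},2)$.
\end{proof}

\subsection{The case of several long axes.}\label{ss:several}

Write $a\preceq b$ if $\la E(a)$ embeds in $\oE(b)$ for all $\la<1$. This
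relation is transitive and does not depend on the order of the axes.
Theorem~\ref{thm:main}, with parts (i) and (iii) of Lemma~\ref{le:adm}, gives
two instances of it. In each of them one axis of the source is restricted
only by volume.

\begin{lemma}\label{le:move}
Suppose that $a_1\cdots a_n\le b_1\cdots b_n$, the axes being in any order.
Then $a\preceq b$ in each of the following cases:
\smallskip

\noindent{\rm(i)} $2a_1\le b_1$, $3a_1\le b_2$, and $a_j\le b_j$ for
$j\ge3$;
\smallskip

\noindent{\rm(ii)} $n\ge3$, $2a_j\le\min(b_j,b_n)$ for $j=1,2$, and
$a_j\le b_j$ for $3\le j<n$. \qed
\end{lemma}

We prove Theorem~\ref{thm:thin} for all our targets. In case (T), let $\be$
be any positive number such that $\overline P$ contains a translate of
$\be\conv(0,e_1,\dots,e_n)$. In case (P), let $\be=1$.

\begin{thm}\label{thm:thin2}
A finite disjoint union of ellipsoids, each having an axis less than
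$\be/C_n$, embeds in $M$ whenever its volume is less than $\vol M$.
\end{thm}

\begin{proof}
The vector $(\be/3,\be,\dots,\be)$ is admissible for $M$. In case (T) this is
Lemma~\ref{le:adm}(i). In case (P), compose the map used there with a linear
projection $Y\to\C^n$ that is finite. Each component of a general fiber then
covers a smooth affine cubic of genus one.

Choose $\be'<\be$ so that each of the given ellipsoids $E(a)$ has an axis
$a_1\le\be'/C_n$. Call an axis {\it long} if it exceeds $\be'$.

\head{Claim:}{\it $a\preceq a'$ for some $a'$ with the same product as $a$,
with at most one long axis, and with an axis of size at most $\be'/3$.}
\medskip

If $n=2$ take $a'=a$. Let $n\ge3$. If $x\le\be'/6$ is an axis and $y,y'$ are
long axes, then $y\ge6x$, and Lemma~\ref{le:move}(i) gives
$$
(x,\ y,\ y',\dots)\ \preceq\
\Bigl(2x,\ 3x,\ \frac{yy'}{6x},\dots\Bigr),
$$
the other axes being unchanged. We say that $x$ has {\it split} into the
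descendants $2x$ and $3x$. A splitting preserves the product, lowers the
number of long axes by one, and leaves an axis $2x\le\be'/3$. There are at
most $n-1$ long axes at the start, so at most $n-2$ splittings are needed.

Starting from $a_1$, split descendants of $a_1$ for as long as there are two
long axes and some descendant is at most $\be'/6$. By the definition of
$\ka$, the sum of $x^{-1/\ka}$ over the current descendants stays equal to
$a_1^{-1/\ka}$. If we were forced to stop with two long axes remaining, we
would have made at most $n-3$ splittings. There would then be at most $n-2$
descendants, all greater than $\be'/6$, and so
$$
a_1^{-1/\ka}<(n-2)(6/\be')^{1/\ka}.
$$
This says that $a_1>\be'/C_n$, a contradiction. The claim follows.

Now list the axes of each $a'$ in nondecreasing order. Then $a_1'\le\be'/3$
and $a_j'\le\be'$ for $j<n$. For $\la>1$ close to $1$ the ellipsoids
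$\la E(a')$ therefore satisfy the hypotheses of Theorem~\ref{thm:main}, and
embed disjointly in $M$. Each $E(a)$ embeds in the corresponding $\la E(a')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
The volume condition is necessary, and it is sufficient by
Theorem~\ref{thm:thin2} with $\be=b_1$. Given $C<n$, choose $\mu$ with
$\max(C,n^{(n-1)/n})<\mu<n$. The ellipsoid $E(1,n,\dots,n)$ has an axis less
than $\mu/C$ and has less volume than $B(\mu)$. It does not embed in
$\oB(\mu)$, since the $n$th term of its Ekeland--Hofer list is $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:r}]
Since $n-r\ge r$, the $n$th term of the Ekeland--Hofer list is $\min(a,2)$.
Together with volume this proves necessity.

If $\mu>a$ the inclusion is an embedding. In the remaining case $\mu>2$.
Increasing $a$ if necessary, we may then assume that $\mu_0=a^{r/n}$
satisfies $2\le\mu_0<\mu$. Group the axes into $r$ triples $(1,1,a)$ and
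$n-3r$ spare axes equal to $1$. Replace one triple by $(\mu_0,\mu_0,\mu_0)$
and multiply each spare axis by $\mu_0^{1/r}$. The product of the axes is
multiplied by $\mu_0^{3+(n-3r)/r}/a=1$. So, by Lemma~\ref{le:move}(ii), the
old list of axes is $\preceq$ the new one. After $r$ such steps all axes
equal $\mu_0$, and $\mu_0<\mu$.
\end{proof}

\end{document}
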